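\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\id}{id}

\title{Rigidity of orbit spaces of pseudo-Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how much of a pseudo-Anosov flow on a closed $3$-manifold can be recovered from its orbit space, viewed as a plane with two foliations and no group action. For an Anosov flow, we show that the fundamental group has finite index in the automorphism group of this plane if and only if the manifold is hyperbolic and the flow is not $\R$-covered. The index is also finite for every quasigeodesic pseudo-Anosov flow on a hyperbolic manifold.

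It follows that these flows are determined, up to finite covers, by the topology of their bifoliated planes, and that any topological equivalence between their sphere-filling curves is a M\"obius transformation. On toroidal manifolds, by contrast, one non-$\R$-covered plane can be the orbit space of infinitely many incommensurable Anosov flows.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the classification of pseudo-Anosov flows in dimension $3$. If $\phi$ is such a flow on a closed manifold $M$, the orbits of its lift to the universal cover form a plane $P_\phi$, the \emph{orbit space} \cite{Bar95,Fen94,FM01}. The weak stable and unstable foliations project to two transverse, possibly singular, foliations of $P_\phi$, which are preserved by $\pi_1(M)$. Barbot \cite{Bar95} proved that this action determines $\phi$ up to orbit equivalence.

Several recent theorems show that much of this data is redundant, provided one keeps the group. Barthelm\'e, Frankel and Mann \cite{BFM25} recover a transitive flow, up to finite ambiguity, from the list of elements having a fixed point. Barthelm\'e, Bonatti and Mann \cite{BBMa} recover any flow from the action on the circle at infinity $\partial P_\phi$. Here we keep the plane and forget the group.

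\subsection*{The plane without its group}
An \emph{isomorphism} of bifoliated planes is a homeomorphism carrying each foliation to the corresponding one, and $\Aut(P)$ denotes the group of all isomorphisms from $P$ to itself. No metric or equivariance condition is imposed. A flow and its lifts to finite covers have the same orbit space, so the natural problem is the following.

\begin{quote}
\emph{When does $\pi_1(M)$ have finite index in $\Aut(P_\phi)$? Does the bifoliated plane determine the flow up to finite covers?}
\end{quote}

For $\R$-covered Anosov flows the plane remembers almost nothing: it is either trivial or skew, and its automorphism group is uncountable. At the other extreme are the singular flows without perfect fits. For these a positive answer can be read from the Agol--Gu\'eritaud construction, which builds a veering triangulation from the plane alone \cite{Gue16,SS24}. That argument applies to no Anosov flow, since all of them except suspensions have perfect fits. Camargo \cite{Cam} has described the planes of some families of Anosov flows obtained by gluing along tori. To our knowledge, the problem was open for every non-$\R$-covered Anosov flow on a hyperbolic manifold. It is complementary to the problem of recognizing which group actions come from flows, for which see \cite{BFeM,MT}.

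\subsection*{Statement of results}
Our first result answers the first question for all Anosov flows.

\begin{theorem}[Finite index]\label{thm:anosov}
Let $\phi$ be an Anosov flow on a closed $3$-manifold $M$. Then $\pi_1(M)$ has finite index in $\Aut(P_\phi)$ if and only if $M$ is hyperbolic and $\phi$ is not $\R$-covered.
\end{theorem}

The main implication comes from a statement that allows singular orbits.

\begin{theorem}\label{thm:main}
Let $\phi$ be a pseudo-Anosov flow on a closed $3$-manifold $M$. If $P_\phi$ is not trivial and every chain of lozenges in $P_\phi$ is finite, then $\pi_1(M)$ has finite index in $\Aut(P_\phi)$.
\end{theorem}

By work of Fenley \cite{Fen16}, the hypothesis holds for quasigeodesic pseudo-Anosov flows on hyperbolic manifolds (Lemma \ref{lem:qg}). Fenley also proved that every non-$\R$-covered Anosov flow on a closed hyperbolic $3$-manifold is quasigeodesic \cite{Fen22}. We obtain the following answer to the second question.

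\begin{theorem}[The plane determines the flow]\label{thm:rigid}
Let $M$ be a closed hyperbolic $3$-manifold, and let $\phi$ be a non-$\R$-covered Anosov flow or, more generally, a quasigeodesic pseudo-Anosov flow on $M$. Let $\psi$ be a pseudo-Anosov flow on any closed $3$-manifold $N$. Then every isomorphism $P_\phi\to P_\psi$ is induced by an orbit equivalence between lifts of $\phi$ and $\psi$ to finite covers. Moreover, the inclusion $\pi_1(M)\subset\Isom(\mathbb H^3)$ extends to an embedding of $\Aut(P_\phi)$ as a cocompact lattice.
\end{theorem}

In particular, the plane determines the commensurability class of $M$, and every group acting faithfully on it by automorphisms is isomorphic to a discrete group of isometries of $\mathbb H^3$.

\smallskip
\noindent\textbf{Sphere-filling curves.}
A flow as in Theorem \ref{thm:rigid} has an equivariant sphere-filling curve $e_\phi\colon\partial P_\phi\to\partial\mathbb H^3$, generalizing that of Cannon and Thurston \cite{Fen16}. The topology of this curve determines the conformal structure of the sphere.

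\begin{corollary}\label{cor:curve}
Let $\phi,\psi$ be quasigeodesic pseudo-Anosov flows on closed hyperbolic $3$-manifolds. Suppose that $\beta\circ e_\phi=e_\psi\circ\alpha$, where $\alpha\colon\partial P_\phi\to\partial P_\psi$ and $\beta\colon\partial\mathbb H^3\to\partial\mathbb H^3$ are homeomorphisms. Then $\beta$ is a M\"obius transformation, possibly reversing orientation, and $\phi$ and $\psi$ are orbit equivalent up to finite covers and time reversal.
\end{corollary}

\noindent\textbf{Toroidal manifolds.}
If $\pi_1(M)$ contains $\Z^2$, then its index in $\Aut(P_\phi)$ is infinite, with or without singular orbits (Proposition \ref{prop:twist}). Commensurability can also fail.

\begin{proposition}\label{prop:example}
There are infinitely many non-$\R$-covered Anosov flows, on pairwise incommensurable closed $3$-manifolds, whose bifoliated planes are all isomorphic.
\end{proposition}

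\noindent\textbf{The method.}
The proof of Theorem \ref{thm:main} adapts the construction of Smale chains in \cite{BBMa}. There one starts from the closure of the set of periodic points, which has a product structure. Since there are no infinite product regions, a gap in this set produces a lozenge. Each such lozenge forces another at each of its corners, and an infinite chain results. We run this argument on the fixed set of a single automorphism, and conclude that an orientation-preserving automorphism with two fixed points on a leaf is the identity. The passage to finite index uses a second idea from \cite{BBMa}, that discreteness of pivots and prongs controls point stabilizers.

The arguments of \cite{BBMa} rely on each group element being hyperbolic at its fixed points, and an arbitrary automorphism comes with no such property. Our substitute is Proposition \ref{prop:ruler}: each half-leaf of a periodic point carries a discrete subset which is invariant under every automorphism fixing the half-leaves at that point.

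\subsection*{Outline}
Section \ref{sec:prelim} contains background. In Section \ref{sec:double} we show that a leaf with two perfect fits on the same side is periodic, and in Section \ref{sec:ruler} we use this to construct the invariant discrete sets. Section \ref{sec:fix} contains the proof of Theorem \ref{thm:main}, and Section \ref{sec:conseq} those of Theorem \ref{thm:rigid} and Corollary \ref{cor:curve}. Section \ref{sec:examples} treats toroidal manifolds and completes the proof of Theorem \ref{thm:anosov}.

\section{Preliminaries: lozenges and strips}\label{sec:prelim}

\subsection{Structure of the orbit space}
Throughout, $\phi$ is a smooth or topological pseudo-Anosov flow on a closed $3$-manifold $M$, and $G=\pi_1(M)$ acts faithfully on $P=P_\phi$. We call the leaves of the stable foliation $\cF^+$ \emph{vertical} and those of the unstable foliation $\cF^-$ \emph{horizontal}. Reversing the flow exchanges the two, so each statement below also holds with their roles switched. A vertical and a horizontal leaf meet at most once, and a leaf contains at most one singular point.

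A \emph{half-leaf} at $x$ is a component of $\cF^\pm(x)\smallsetminus\{x\}$. The half-leaves at $x$ are cyclically ordered and alternately vertical and horizontal. There are at least four, and two consecutive ones bound a \emph{quadrant}. A \emph{ray} is a properly embedded copy of $[0,\infty)$ in a leaf. A point or leaf is \emph{periodic} if its stabilizer in $G$ is nontrivial. There are countably many periodic leaves.

\begin{definition}
A \emph{rectangle} is an embedded copy of $[0,1]^2$ on which $\cF^\pm$ are the coordinate foliations. Singular points are allowed on its boundary. A \emph{rectangle with ideal corners} is defined in the same way, except that some corners of the square are removed and the embedding is required to be proper.
\begin{enumerate}[label=(\roman*)]
\item If there is one ideal corner, the two rays ending there make a \emph{perfect fit}.
\item If there are two opposite ideal corners, the region is a \emph{lozenge}. By its \emph{corners} we mean the two that remain.
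\item If there are two adjacent ideal corners, the region is a \emph{collar} of the side which joins them.
\end{enumerate}
\end{definition}

A quadrant at $x$ contains at most one lozenge with corner $x$. If it contains one, we say briefly that the quadrant \emph{is a lozenge}. Lozenges and their corners are the edges and vertices of a graph, and a \emph{chain} is a connected subgraph. A \emph{line of lozenges} is a chain in which consecutive lozenges share a side and one leaf crosses them all. A \emph{pivot} is the common corner of two lozenges sharing a side. We write $D$ for the set of all pivots and singular points.

The following facts go back to Barbot and Fenley. See \cite[Section 2]{BBMa} and \cite{BM} for proofs in this generality.

\begin{enumerate}[label=(P\arabic*)]
\item\label{P:hyp} Singular points are periodic. A periodic leaf has infinite cyclic stabilizer and contains exactly one periodic point. A nontrivial element of $G$ fixing this point contracts one of its two leaves and expands the other.
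\item\label{P:tri} Either $P$ is trivial (the product $\R\times\R$) or skew (a diagonal band in $\R\times\R$), or it has a singular point or a pair of nonseparated leaves. The first two cases are the $\R$-covered ones.
\item\label{P:prod} If $P$ is nontrivial, it has no infinite product region. That is, the vertical rays issuing from one side of a nondegenerate horizontal segment cannot all meet the same horizontal leaves.
\item\label{P:fit} If a ray from a periodic point $c$ makes a perfect fit, this perfect fit belongs to a lozenge with corner $c$.
\item\label{P:nonsep} Any family of pairwise nonseparated leaves consists of leaves containing sides of a single line of lozenges.
\item\label{P:disc} The set $D$ is closed and discrete.
\end{enumerate}

By \ref{P:disc}, the orbits in $M$ corresponding to $D$ meet each compact transversal in a finite set. So $D$ consists of periodic points and is a finite union of $G$-orbits. It is invariant under $\Aut(P)$, because its definition does not mention $G$.

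\subsection{Finite chains}

\begin{lemma}\label{lem:qg}
If $M$ is hyperbolic and $\phi$ is quasigeodesic, then $P$ is nontrivial and every chain of lozenges is finite.
\end{lemma}

\begin{proof}
A flow with trivial orbit space is a suspension Anosov flow, so $P$ is nontrivial. The Main Theorem and Theorem C of \cite{Fen16} give a bound on the length of any sequence of distinct leaves in which consecutive ones make a perfect fit. Each leaf makes finitely many perfect fits, at most one on each side of each end. Hence the equivalence relation on leaves generated by perfect fits has finite classes. Each leaf through one corner of a lozenge makes a perfect fit with a leaf through the other corner. So the leaves through the corners of a chain lie in at most two classes, and there are finitely many corners.
\end{proof}

\emph{From now until the end of Section \ref{sec:fix}, we assume that $P$ is nontrivial and that all chains of lozenges are finite.} The skew plane has infinite chains, so $D\neq\emptyset$ by \ref{P:tri} and \ref{P:nonsep}.

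\begin{lemma}[Parity]\label{lem:parity}
Every chain is a finite tree. In particular, if each point of $P$ is a corner of an even number of lozenges from a set $\mathcal A$, then $\mathcal A$ is empty.
\end{lemma}

\begin{proof}
Let $L\neq L'$ be lozenges with corners $c,c'$ and $c',c''$ respectively. The leaves through $c$ are disjoint from those through $c'$, so they lie in the quadrant at $c'$ containing $L$. Hence the quadrant at $c'$ containing $L'$ is strictly contained in the quadrant at $c$ containing $L$. It follows that a chain has no cycles. For the second statement, a finite tree with at least one edge has a vertex of valence one.
\end{proof}

\subsection{Strips}
Let $\sigma=[a,b]$ be a horizontal segment with no singular point in its interior, and choose one of its sides. The rectangles on that side having $\sigma$ as a side are nested. We call their union $S$ the \emph{strip based on $\sigma$}. For $y\in\sigma$, consider the vertical arc of $S$ issuing from $y$. If it is a ray we set $t(y)=\infty$. Otherwise we let $t(y)\in P$ be the other endpoint of its closure. An interior point $y$ of $\sigma$ is \emph{exceptional} if $t(y)$ is $\infty$ or a singular point.

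The next lemma is a standard description of how a strip ends; compare \cite[Section 4]{BBMa}.

\begin{lemma}\label{lem:strip}
\leavevmode
\begin{enumerate}
\item The set where $t$ is finite is open in $\sigma$, and $t$ embeds each of its components in a horizontal leaf.
\item There are finitely many exceptional points.
\item If $t(y)=\infty$ and $y'\neq y$ is close to $y$, then the closure of the part of $S$ over $[y,y']$ is a rectangle with one ideal corner, at the end of the ray from $y$.
\item If there are no exceptional points, then $t(a)=\infty$ or $t(b)=\infty$, and $\overline S$ is a rectangle with the corresponding one or two ideal corners.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t(y)$ is finite, the horizontal segments of $S$ accumulate at $t(y)$ from one side, and the local model of the foliations there gives (1).

The leaves obtained from the components in (1) are limits of one family of leaves, so they are pairwise nonseparated. They are distinct, since otherwise a ray of $S$ would be enclosed in a compact disk. By \ref{P:nonsep} there are finitely many of them. The set $\{t=\infty\}$ has empty interior by \ref{P:prod}, so it is finite. Each of the leaves has at most one singular point, which gives (2).

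For (3), $t$ is finite on $(y,y']$. If $t(y'')$ converged to a point $q$ as $y''\to y$, the local model at $q$ would give $t(y)=q$. So $t((y,y'])$ is a ray, and it makes a perfect fit with the ray from $y$.

For (4), suppose $t$ is finite everywhere. Then $\overline S$ is a rectangle with no singular point in the interior of its top side. It can therefore be made taller, contrary to the definition of $S$. The rest follows from (1) and (3).
\end{proof}

\section{Leaves with two perfect fits on the same side}\label{sec:double}

The following statement is where we use the recurrence of the flow. The idea of following a perfect fit forward along an orbit is taken from \cite{Fen16}.

\begin{proposition}\label{prop:collar}
Suppose that a line $l$ in a leaf has a collar. Then $l$ contains a pivot $c$, and the two perfect fits of the collar belong to lozenges with corner $c$.
\end{proposition}

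\begin{proof}
If the leaf is periodic, then its periodic point $c$ lies on $l$. The collar meets two adjacent quadrants at $c$, and \ref{P:fit} gives the result. So assume for a contradiction that $l$ is a vertical leaf which is not periodic. In particular it is nonsingular.

Fix a collar $C$ whose side opposite to $l$ lies in a nonsingular leaf. Choose $x\in l$ on a nonperiodic horizontal leaf, and let $\sigma$ be the horizontal segment crossing $C$ from $x$. Let $B$ be the union of all collars of $l$ on the same side as $C$. Then $B$ is the union of $C$ and the strip based on the side of $C$ opposite to $l$. By Lemma \ref{lem:strip}(2), only finitely many of the horizontal leaves meeting $l$ have a ray in $B$. Call them $m_1,\dots,m_j$, where possibly $j=0$.

\begin{claim}\label{claim:returns}
There are a rectangle $R$, points $z,z'\in R$, and two sequences $(g_n)$, $(g_n')$, each of distinct elements of $G$, with the following properties for a suitable choice of left and right in $R$.
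\begin{enumerate}[label=(\alph*)]
\item The points $g_nx$ and $g'_nx$ lie in $R$ and converge to $z$ and $z'$ respectively, and $z'$ is strictly to the left of $z$.
\item The segments $g_n\sigma$ and $g'_n\sigma$ leave these points towards the left, and each compact set contains only finitely many of them.
\end{enumerate}
\end{claim}

\begin{proof}
Take a Markov partition for $\phi$ (see \cite{Iak}). Lift each of its rectangles once to the universal cover and project it to $P$, obtaining $R_1,\dots,R_p$. The successive passages of the forward orbit of $x$ through the partition give elements $\gamma_n\in G$ with $\gamma_nx\in R_{i_n}$. Those with the same index $i_n$ are distinct. The forward flow expands unstable segments without bound, so each compact set contains only finitely many of the segments $\gamma_n\sigma$.

The vertical segments of the rectangles $R_i$ are coded by their forward itineraries, and the coding map is continuous and finite-to-one. The itinerary of $x$ is not eventually periodic, since otherwise $\gamma_nl=\gamma_{n'}l$ for some $\gamma_n\neq\gamma_{n'}$. A one-sided sequence which is not eventually periodic has infinite $\omega$-limit set under the shift. Therefore the points $\gamma_nx\in R_{i_n}$ accumulate on infinitely many vertical segments. There are finitely many choices for the rectangle and for the direction of $\gamma_n\sigma$ in it. For one such choice there are two distinct accumulation segments, and the claim follows.
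\end{proof}

Fix a large $n$. The leaf $g_nl$ crosses $R$ to the right of $z'$, and $g_n\sigma$ passes beyond the left side of $R$. Hence $g_nC$ contains the part of $R$ to the left of $g_nl$, and $z'$ is in its interior.

For large $k$, the leaf $g'_kl$ thus crosses $g_nC$ in a compact vertical segment $\nu$. The collar $g'_kC$ lies to the left of $g'_kl$ and contains the rectangle spanned by $\nu$ and $g'_k\sigma$. Attaching this rectangle to the part of $g_nC$ between $\nu$ and $g_nl$ gives another collar of $g_nl$. Therefore
\[ g'_k\sigma\subset g_nB\qquad\text{for all large }k. \]
These segments start near $z'$ and are not contained in a compact set. By Lemma \ref{lem:strip}(1), the leaf $m=\cF^-(z')$ has a ray in $g_nB$. So $m$ is one of $g_nm_1,\dots,g_nm_j$.

This holds for all large $n$. Passing to a subsequence, we may assume that $g_nm_1=m$ for all $n$. The elements $g_ng_1^{-1}$ are then distinct elements of the stabilizer of $m$. Let $c$ be the periodic point of $m$, and let $\sigma_1=m_1\cap C$. The endpoint $m\cap g_1l$ of $g_1\sigma_1$ is not $c$, because $l$ is not periodic. By \ref{P:hyp}, along a subsequence either the segments $g_n\sigma_1$ shrink to $c$, or their endpoints $m\cap g_nl$ go to infinity. But these endpoints converge to a point of $R$ on the vertical segment of $z$, and the segments all contain $z'$. This is a contradiction.
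\end{proof}

\section{Invariant discrete sets on periodic leaves}\label{sec:ruler}

For a periodic point $c$, let $H_c\subset\Aut(P)$ be the group of automorphisms fixing $c$ and each half-leaf at $c$. It preserves orientation, has finite index in the stabilizer of $c$, and contains a nontrivial element of $G$. Each half-leaf at $c$ is a line without singular points, on which this element acts freely.

\begin{proposition}\label{prop:ruler}
Let $c$ be a periodic point and $r$ a half-leaf at $c$. Then $r$ contains a nonempty, closed, discrete, $H_c$-invariant subset. Consequently, an element of $H_c$ which fixes one point of $r$ fixes points arbitrarily far along $r$.
\end{proposition}

\begin{proof}
If $c$ and $c'$ are the corners of a lozenge, then $H_c$ preserves this lozenge. So $c'$ is periodic and $H_{c'}=H_c$. Let $V$ be the set of corners of the maximal chain through $c$, with $V=\{c\}$ if $c$ is not a corner. Write $H=H_c$ and fix a nontrivial $g\in G\cap H$.

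Call a half-leaf at a point of $V$ \emph{good} if it contains a nonempty $H$-invariant set which is a finite union of $\langle g\rangle$-orbits. Such a set is closed, discrete, and ordered like $\Z$. The group $H$ acts on it by translations, so an element with a fixed point on the half-leaf fixes the set pointwise. It therefore suffices to show that all half-leaves at points of $V$ are good.

Suppose that $r_0,r_1$ bound a quadrant at $v\in V$ which is not a lozenge. For $y\in r_0$, take the strip based on $[v,y]$ in this quadrant and let $\theta(y)=t(v)$. This is finite by Lemma \ref{lem:strip}(3) and \ref{P:fit}. We obtain a monotone, $H$-equivariant map
\[ \theta\colon r_0\to r_1 .\]

\begin{claim}
At least one half-leaf at a point of $V$ is good.
\end{claim}

\begin{proof}
By Lemma \ref{lem:parity}, some $v\in V$ is a corner of at most one lozenge. So there is a half-leaf $r_0$ at $v$, say horizontal, such that neither adjacent quadrant is a lozenge. Let $\theta_1,\theta_2$ be the two corresponding maps, and let $U_i\subset r_0$ be the open set where $\theta_i$ is locally constant. These sets are $H$-invariant. Their components are relatively compact in $r_0$: any other component would be $g$-invariant, and $g$ would fix the value of $\theta_i$ on it.

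Let $y\in r_0$ lie on a nonsingular vertical leaf, and suppose that $t(y)$ is finite for the strip based on $[v,y]$ in the $i$-th quadrant. By Lemma \ref{lem:strip}(4), there is an exceptional point $y_0\in(v,y)$. For $y'\in(y_0,y]$, this point prevents the strip based on $[v,y']$ from being any taller. On the other hand, the compact vertical segment $[y,t(y)]$ has a product neighborhood, so the strip can be widened slightly past $y$ without losing height. Thus $y\in U_i$.

Consequently, if $y\notin U_1\cup U_2$, then either $\cF^+(y)$ is singular, or $t(y)=\infty$ on both sides. In the second case $\cF^+(y)$ has a collar, by Lemma \ref{lem:strip}(3). By Proposition \ref{prop:collar}, the leaf is periodic in both cases. Hence $r_0\smallsetminus(U_1\cup U_2)$ is countable.

Since $\langle g\rangle$ acts cocompactly on $r_0$, there is a minimal nonempty closed $H$-invariant subset $E\subset r_0$. If $E$ meets some $U_i$, then $E\subset U_i$ by minimality. By compactness, the components of $U_i$ meeting $E$ form finitely many $\langle g\rangle$-orbits, and their endpoints show that $r_0$ is good. Otherwise $E$ is countable and closed, so it has an isolated point. By minimality all its points are isolated, and $E$ itself shows that $r_0$ is good.
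\end{proof}

It remains to pass from one half-leaf to all of them. An $H$-equivariant map from a good half-leaf to another half-leaf shows that the second is good. There are such maps in both directions between the two sides of a quadrant which is not a lozenge. The product structure of a lozenge also gives such maps between its opposite sides.

So a quadrant at a point of $V$ with exactly one good side is a lozenge, and this lozenge has exactly one good side at its other corner as well. Around any point, the number of quadrants with exactly one good side is even. By Lemma \ref{lem:parity} there are none. Thus at each point of $V$ either all half-leaves are good or none is. Since the chain is connected, the claim finishes the proof.
\end{proof}

\section{Fixed sets of automorphisms and finite index}\label{sec:fix}

We can now carry out the argument described in the introduction.

\begin{theorem}[Unique continuation]\label{thm:continuation}
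An orientation-preserving automorphism $h$ of $P$ which fixes two distinct points of a leaf is the identity.
\end{theorem}

\begin{proof}
Since $h$ fixes a segment of the leaf and preserves orientation, it fixes every end of that leaf. So $h$ has a fixed point on the circle $\partial P$, and all its periodic points there are fixed. It follows that, at every fixed point, $h$ preserves each half-leaf and each quadrant. Note also that $h$ fixes any point of $D$ on an invariant leaf, since a leaf contains at most one such point.

Call a half-leaf at a fixed point \emph{free} if it contains no fixed point of $h$. A free half-leaf contains no singular point, so its closure is a ray. Call a quadrant at a fixed point \emph{mixed} if exactly one of its two half-leaves is free.

\begin{claim}\label{claim:mixed}
A mixed quadrant is a lozenge.
\end{claim}

\begin{proof}
Let $x$ be the fixed point. We draw the quadrant as the upper right one, with the free half-leaf $r$ horizontal. Choose a fixed point $d$ on the vertical half-leaf such that $(x,d)$ contains no singular point. The strip based on $[x,d]$ in this quadrant is $h$-invariant. Since $r$ is free, we have $t(x)=\infty$ for this strip. By Lemma \ref{lem:strip}(3), there is a rectangle $R$ with bottom side $\bar r$ and one ideal corner, at the bottom right.

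Let $S$ be the strip based on the top side of $R$ and lying above it. Then $R\cup S$ is the union of all such rectangles with bottom side $\bar r$, so it is $h$-invariant. The exceptional points of $S$ project vertically to a finite $h$-invariant subset of $r$. This subset is fixed pointwise, hence empty. By Lemma \ref{lem:strip}(4), at least one top corner of $\overline S$ is ideal. If only the top left corner is ideal, then $R\cup\overline S$ is a lozenge with corner $x$.

Suppose then that the top right corner is ideal. The right side of $R\cup S$ is an $h$-invariant line with a collar. By Proposition \ref{prop:collar} it contains a pivot $c$, and the perfect fit at the end of $r$ belongs to a lozenge $L$ with corner $c$. Let $c'$ be the other corner of $L$, and let $r'$ be the half-leaf at $c'$ with the same end as $r$. The map $h$ fixes $c$, so $h\in H_c=H_{c'}$. Since $c'$ is fixed, it does not lie in $r$, and therefore $r\subset r'$. If $x\neq c'$, then $x$ is a last fixed point of $h$ along $r'$, contrary to Proposition \ref{prop:ruler}. So $x=c'$, and the quadrant is the lozenge $L$.
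\end{proof}

\begin{claim}\label{claim:none}
There are no mixed quadrants.
\end{claim}

\begin{proof}
The lozenge given by Claim \ref{claim:mixed} is $h$-invariant, and its product structure conjugates the actions of $h$ on opposite sides. Away from the corners, one pair of opposite sides contains fixed points and the other does not. Hence the lozenge is also a mixed quadrant at its other corner. The number of mixed quadrants around any fixed point is even, so Lemma \ref{lem:parity} applies.
\end{proof}

\begin{claim}\label{claim:connected}
The intersection of $\Fix(h)$ with any leaf is connected.
\end{claim}

\begin{proof}
If not, some leaf contains a segment $[a,b]$ whose only fixed points are its endpoints. Its interior has no singular point. A strip based on $[a,b]$ is $h$-invariant, so as before it has no exceptional points. Its top side $\tau=t((a,b))$ is invariant and contains no fixed point. If $t(a)=t(b)=\infty$, then $\tau$ has a collar. It then contains a point of $D$ by Proposition \ref{prop:collar}, and this point is fixed, a contradiction. So we may assume that $t(b)=\infty$ and $t(a)$ is finite. At the fixed point $t(a)$, the half-leaf $\tau$ is free and an adjacent half-leaf contains $a$. This contradicts Claim \ref{claim:none}.
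\end{proof}

Let $U$ be the interior of $\Fix(h)$. Suppose that a leaf segment $\sigma$ without singular points is fixed pointwise. For either strip based on $\sigma$, the map $h$ fixes $y$ and $t(y)$ whenever $t(y)$ is finite. By Claim \ref{claim:connected} and continuity, it fixes the whole strip. So the interior of $\sigma$ lies in $U$. In particular $U\neq\emptyset$, by the hypothesis on $h$ and Claim \ref{claim:connected}.

Let $l$ be a nonsingular leaf meeting $U$. Then $l$ and all nearby leaves of the same foliation are invariant. If the interval $\Fix(h)\cap l$ had an endpoint $z$, a short transverse leaf segment centered at $z$ would be fixed pointwise. This would give $z\in U$, which is absurd. So $l$ is fixed pointwise, and $l\subset U$.

Thus $U$ contains every nonsingular leaf that it meets. Such leaves are dense in both foliations, so $\overline U$ is open as well as closed. We conclude that $h=\id$.
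\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\Gamma=\Aut(P)$ and let $c$ be a periodic point. The group $H_c$ acts by translations on the copy of $\Z$ given by Proposition \ref{prop:ruler}. This action is faithful by Theorem \ref{thm:continuation}, so $H_c$ is infinite cyclic. As it contains a nontrivial element of $G$, the stabilizer $G_c$ has finite index in $\Gamma_c$.

Now take $c\in D$. Its $\Gamma$-orbit lies in $D$, so it is a finite union of $G$-orbits, say those of $c_i=\gamma_ic$ for $1\le i\le n$. Then
\[ \Gamma=\bigcup_{i=1}^n G\,\Gamma_{c_i}\gamma_i, \qquad\text{and so}\qquad [\Gamma:G]\le\sum_{i=1}^n[\Gamma_{c_i}:G_{c_i}]<\infty. \qedhere\]
\end{proof}

\section{The plane determines the flow}\label{sec:conseq}

We use three further results.
\begin{itemize}
\item An isomorphism of orbit spaces which conjugates the actions of the fundamental groups is induced by an orbit equivalence (\cite{Bar95}; see \cite{BM} for the singular case).
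\item For a non-$\R$-covered pseudo-Anosov flow on a hyperbolic manifold, the nonsingular periodic points which are not corners of lozenges are dense in $P$. Each is the only fixed point of every nontrivial element of its stabilizer in $G$. This is proved in \cite[Section 2]{BFM25} for transitive flows, and flows on hyperbolic manifolds are transitive \cite{BBMa}.
\item Suppose that, in each of two orbit spaces, we are given a set of leaves whose vertical and horizontal members each have dense union. A homeomorphism between the circles at infinity which matches the pairs of endpoints of these leaves extends to an isomorphism of the planes, possibly after exchanging the two foliations \cite[Corollary E]{BBMb}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $u\colon P_\phi\to P_\psi$ be an isomorphism. By Lemma \ref{lem:qg}, the plane $P_\phi$ satisfies the hypothesis of Theorem \ref{thm:main}. This hypothesis involves only the bifoliated plane, so $P_\psi$ satisfies it too. Hence $u\pi_1(M)u^{-1}$ and $\pi_1(N)$ both have finite index in $\Aut(P_\psi)$. Their intersection defines finite covers of $M$ and $N$ for which $u$ is equivariant. So $u$ is induced by an orbit equivalence of the lifted flows.

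For the last statement, let $G_0\subset\pi_1(M)$ be a normal subgroup of finite index in $\Aut(P_\phi)$. By Mostow rigidity, the action by conjugation on $G_0$ defines a homomorphism $\Aut(P_\phi)\to\Isom(\mathbb H^3)$ extending the inclusion of $\pi_1(M)$. Its image contains $\pi_1(M)$ with finite index, so it is a cocompact lattice. An element of the kernel commutes with $G_0$. It therefore fixes every nonsingular non-corner periodic point, and is the identity by density.
\end{proof}

The next argument follows the way in which the plane is recovered from its boundary in \cite[Section 7]{BBMa}.

\begin{proof}[Proof of Corollary \ref{cor:curve}]
By \cite{Fen16}, the fibers of $e_\phi$ are the classes of the equivalence relation generated by identifying the ideal points of each leaf. So each fiber with exactly two points is the pair of endpoints of a leaf. Let $\ell_\phi$ be the set of leaves arising in this way.

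Distinct leaves with a common ideal point are joined by a sequence of perfect fits \cite[Section 3]{BFM25}. By \ref{P:fit}, the leaves through a nonsingular non-corner periodic point make no perfect fit, so they belong to $\ell_\phi$. Thus $\ell_\phi$ is dense in both foliations, and the same holds for $\ell_\psi$.

The map $\alpha$ sends fibers to fibers, so it matches the endpoints of $\ell_\phi$ with those of $\ell_\psi$. After reversing $\psi$ if necessary, $\alpha$ extends to an isomorphism $P_\phi\to P_\psi$. By Theorem \ref{thm:rigid}, this is induced by an orbit equivalence of finite covers. The curves are equivariant and surjective, so $\beta$ conjugates two cocompact lattices. By Mostow rigidity, it is a M\"obius transformation.
\end{proof}

\section{Examples on toroidal manifolds}\label{sec:examples}

\subsection{Twisting along a chain of lozenges}
An infinite periodic chain gives rise to an automorphism which can be thought of as a Dehn twist along a single lift of a torus. It shows that finiteness of chains cannot be dropped from Theorem \ref{thm:continuation}.

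\begin{proposition}\label{prop:twist}
Let $\phi$ be a pseudo-Anosov flow on a closed $3$-manifold. If $\phi$ is $\R$-covered, or if $G$ contains $\Z^2$, then $G$ has infinite index in $\Aut(P)$.
\end{proposition}

\begin{proof}
The trivial and skew planes have uncountable automorphism groups. So assume that $P$ is nontrivial and $\Z^2\subset G$. By \cite[Section 5]{BF13}, this subgroup preserves a bi-infinite chain $(L_i)_{i\in\Z}$, where $L_i$ has corners $c_i,c_{i+1}$ and the $c_i$ are distinct. One element translates the chain, and a nontrivial element $g$ fixes each $c_i$ and all its half-leaves.

Let $Q_i^-$ and $Q_i^+$ be the open quadrants at $c_i$ containing the interiors of $L_{i-1}$ and $L_i$. The complement of their union consists of two closed sectors with vertex $c_i$, one of which may be a single ray. Each contains one side of $L_{i-1}$ and one side of $L_i$. Name them $A_i$ and $B_i$, inductively, so that $A_i$ and $A_{i+1}$ contain opposite sides of $L_i$. The same then holds for $B_i$ and $B_{i+1}$.

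Define $T=g$ on each $A_i$ and $T=\id$ on each $B_i$. On $L_i$, take product coordinates in which the first coordinate parametrizes the sides lying in $A_i$ and $A_{i+1}$. Write $g=(g_1,g_2)$ in these coordinates and set $T=(g_1,\id)$. These definitions agree on the sides. They give a foliation-preserving homeomorphism of the complement of the closed set
\[ X=\bigcap_iQ_i^+\ \cup\ \bigcap_iQ_i^-. \]

If $X$ is empty, then $T\in\Aut(P)$. Otherwise the sides of the $L_i$ accumulate at a point of $\partial X$. The corners do not accumulate, since they come from finitely many periodic orbits, so some leaf crosses infinitely many $L_i$. A leaf leaving $L_i$ through a side at $c_{i+1}$ stays in the adjacent quadrant at $c_{i+1}$. It can reach later lozenges only if that side is shared with $L_{i+1}$. By periodicity, the whole chain is therefore a line of lozenges, that is, a scalloped region \cite[Section 2]{BBMa}. Each point of $\partial X$ then has a neighborhood in $X\cup\bigcup L_i$, in which the leaves running along the line cross into $X$. In this case we take the $B_i$ to be the shared sides. Then $T$ preserves each $L_i$ and each leaf running along the line, so it extends by the identity on $X$ to an automorphism.

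For $n\neq0$, the map $T^n$ is nontrivial and fixes a half-leaf pointwise. By \ref{P:hyp} it is not in $G$, so the cosets $GT^n$ are distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
If $M$ is hyperbolic and $\phi$ is not $\R$-covered, then $\phi$ is quasigeodesic by \cite{Fen22}, and we apply Lemma \ref{lem:qg} and Theorem \ref{thm:main}. Conversely, suppose the index is finite. By Proposition \ref{prop:twist}, the flow is not $\R$-covered and $\pi_1(M)$ contains no $\Z^2$. Since $M$ is aspherical, it is hyperbolic by geometrization.
\end{proof}

\subsection{Incommensurable flows with the same plane}
The following flows are obtained from the Franks--Williams flow \cite{FW80} by the surgery of Handel--Thurston and Goodman \cite{HT80,Goo83}. We compare their planes piece by piece along a tree, as Behrstock and Neumann do for graph manifolds \cite{BN08}. See \cite{Cam} for closely related descriptions of planes.

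\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $N_+$ be the attracting piece of the Franks--Williams flow. It is the exterior of the figure-eight knot, and the flow enters transversely through its boundary. It can be chosen so that, in coordinates $(\theta,z)\in\R^2/\Z^2$ on the boundary, the stable foliation consists of the circles $\theta=0,\frac12$ and the curves
\[ z=\kappa\log|\sin2\pi\theta|+\mathrm{const},\qquad\kappa>0. \]
Let $N_-$ be a copy of $N_+$ with the flow reversed. Choose a smooth function $\chi$ with $\chi(\theta+1)=\chi(\theta)+1$, whose derivative is nonnegative and supported in $(\frac14,\frac12)+\Z$. For an integer $k\geq0$, glue $\partial N_-$ to $\partial N_+$ by
\[ (\theta,z)\mapsto\big(\theta+\tfrac14,\ z+k\chi(\theta+\tfrac14)\big). \]
The unstable foliation is sent to the circles $\theta=\frac14,\frac34$ and the curves $z=\kappa\log|\cos2\pi\theta|+k\chi(\theta)+\mathrm{const}$. The difference between the unstable and stable slopes is $k\chi'(\theta)-4\pi\kappa/\sin4\pi\theta$, which never vanishes. By \cite[Proposition 1.1]{BBY17}, we obtain an Anosov flow $\phi_k$ on a closed manifold $M_k$. It is nontransitive, hence not $\R$-covered \cite{Bar95}.

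The gluing torus receives a conformal structure from each of the two hyperbolic pieces. The Teichm\"uller distance between these structures is the same on every JSJ torus of every finite cover of $M_k$. By uniqueness of the JSJ decomposition and Mostow--Prasad rigidity, it is a commensurability invariant. It tends to infinity with $k$, so the $M_k$ fall into infinitely many commensurability classes.

It remains to show that $P_{\phi_0}$ and $P_{\phi_k}$ are isomorphic. On a lift of the torus, a stable and an unstable leaf meet if and only if their projections to the $\theta$-axis meet, and they then meet once. Indeed, when both leaves are graphs, their difference is strictly monotone on the common interval and unbounded at both ends. This criterion does not depend on $k$.

The universal cover of $M_k$ is a tree of copies of $\widetilde N_\pm$, glued along planes $T_e$ indexed by the edges. Working outwards from one vertex, we choose an isomorphism $v\mapsto v'$ between the trees for $M_0$ and $M_k$, together with lifts $j_v$ of the identity of $N_\pm$ taking piece $v$ to piece $v'$. For each edge $e$ with ends $v,w$, we require that $j_v$ and $j_w$ both send $T_e$ to $T_{e'}$ and agree in the $\theta$-coordinate. This can be arranged at each new vertex, since the deck group of $\widetilde N_\pm$ is transitive on boundary planes and contains the integer translations of each.

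The orbits meeting piece $v$ form an open set $P_v\subset P_{\phi_0}$. It is the disjoint union of the planes $T_e$ adjacent to $v$ and the set $\Lambda_v$ of orbits in the lifted attractor or repeller. Define $u=j_v$ on $\Lambda_v$. If $e$ joins an attracting piece $v$ to a repelling piece $w$, define $u$ on $T_e$ by
\[ u(l^+\cap l^-)=j_v(l^+)\cap j_w(l^-), \]
where $l^+$ and $l^-$ are stable and unstable leaves of $T_e$. By the criterion above, this is an isomorphism $T_e\to T_{e'}$. So $u\colon P_{\phi_0}\to P_{\phi_k}$ is a bijection.

Let $v$ be attracting. The map $j_v$ induces a homeomorphism $P_v\to P_{v'}$ preserving the stable foliation, and $u$ sends each stable leaf of $P_v$ to the same leaf as $j_v$ does. Along such a leaf, the two maps agree on $\Lambda_v$ and differ by an orientation-preserving homeomorphism on each complementary interval. Hence $u$ is a homeomorphism on each stable leaf. Each unstable leaf of $P_v$ lies in $\Lambda_v$ or in a single $T_e$, and is sent to an unstable leaf. Thus $u$ is locally a product of two homeomorphisms of intervals on $P_v$. The same holds for repelling pieces, so $u$ is an isomorphism.
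\end{proof}

In these examples the plane forgets the gluing, but the pieces stay the same. We do not know how much of Theorem \ref{thm:rigid} survives piece by piece.

\begin{question}
Let $\phi$ be a pseudo-Anosov flow on a toroidal manifold in which every free homotopy class contains finitely many periodic orbits. Does $P_\phi$ determine the commensurability classes of the hyperbolic pieces of the manifold?
\end{question}

\end{document}
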